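\documentclass[a4paper,10pt]{article}
\usepackage[OT2,T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.4cm]{geometry}

\DeclareSymbolFont{cyrletters}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\Sha}{\mathalpha}{cyrletters}{"58}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\jj}{\mathbf{j}}
\newcommand{\Ecal}{\mathscr{E}}
\newcommand{\Kcal}{\mathscr{K}}
\newcommand{\Lcal}{\mathscr{L}}
\newcommand{\Mcal}{\mathscr{M}}
\newcommand{\Ncal}{\mathscr{N}}
\newcommand{\Ocal}{\mathscr{O}}
\newcommand{\Pcal}{\mathscr{P}}
\newcommand{\Wcal}{\mathscr{W}}
\newcommand{\HHom}{\mathscr{H}\mathrm{om}}
\newcommand{\pD}{{}^{\mathrm{p}}D}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Fr}{Fr}
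\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rk}{rk}

\newtheorem{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{On the Hasse principle for genus one fibrations with a $2$-isogeny over rational function fields over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the Hasse principle for sufficiently general varieties $z^2=b_1r^4+ar^2s^2+b_2s^4$ over $\F_q(t)$, where $a,b_1,b_2$ are forms of even degree $e$ in two or more variables, and we show that their rational points are Zariski dense if there are any. The odd prime power $q$ has to exceed a bound which depends on $e$ but not on the coefficients. The varieties include K3 surfaces, Calabi-Yau varieties and surfaces of Kodaira dimension one. Over number fields, results of this type depend on Schinzel's hypothesis and on the finiteness of Tate-Shafarevich groups. Ours are unconditional.

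\medskip\noindent
{\bf Keywords:} Hasse principle; K3 surfaces; curves of genus one; Tate-Shafarevich groups; Schinzel's hypothesis; global function fields

\medskip\noindent
{\bf MSC 2020:} 14G12, 11G05, 11G40, 11T55, 14F20, 14J28
\end{abstract}

\tableofcontents

\section{Introduction}

A variety $X$ over a global field $K$ satisfies the Hasse principle if the existence of points over all completions $K_v$ implies the existence of a $K$-rational point. Curves of genus one can violate it, but for the total space of a sufficiently general \emph{family} of such curves one expects it to hold. For K3 surfaces over number fields, this is part of Skorobogatov's conjecture~\cite{Sk} that the Brauer-Manin obstruction is the only one. In this article we prove such a statement over $K=\F_q(t)$ for the families
\begin{equation}\label{eq:X}
  X:\quad z^2=b_1r^4+ar^2s^2+b_2s^4 .
\end{equation}
Here $a,b_1,b_2$ are forms of even degree $e$ on a projective space $\PP^N_K$, and $X$ is a double cover of $\PP^N\times\PP^1$. We put $b=b_1b_2$ and $c=a^2-4b$. The fibres over the complement of $bc=0$ in $\PP^N$ are the curves which occur in a descent by a $2$-isogeny.

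The standard approach to pencils of genus one curves is due to Swinnerton-Dyer~\cite{SD} and was developed by Colliot-Th\'el\`ene, Skorobogatov and Swinnerton-Dyer~\cite{CSS} and by Wittenberg~\cite{Wi}. Jacobians with one rational point of order $2$ were treated by Bender and Swinnerton-Dyer~\cite{BS} and by Colliot-Th\'el\`ene~\cite{CT01}; these two papers are the closest to ours. All of this work concerns number fields and assumes both Schinzel's hypothesis and the finiteness of Tate-Shafarevich groups. Over $\Q$, the theorem of Green, Tao and Ziegler can replace the first assumption when all singular fibres are rational~\cite{HSW}, and a recent preprint~\cite{OAI} proves the second in Selmer corank one. Certain Kummer varieties need only the second assumption~\cite{HS}. Over global function fields, there are unconditional results for geometrically rational surfaces~\cite{CT03,Ti}. For fixed $q$, Sawin and Shusterman~\cite{SS1,SS2} proved Schinzel's hypothesis for twin primes and for quadratic polynomials when $q$ is a sufficiently high power of the characteristic; Entin~\cite{En} treated arbitrary degrees in the limit $q\to\infty$.

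In section~\ref{sec:primes}, we prove the form of Schinzel's hypothesis that we need. Following Hast and Matei~\cite{HM} and Sawin~\cite{Sa}, we write divisor sums as traces of Frobenius. As in the work of Ellenberg, Venkatesh and Westerland~\cite{EVW}, a result for fixed $q$ follows from a linear range of vanishing for the cohomology and an exponential bound for the Betti numbers. We obtain the vanishing by restricting, with the affine Lefschetz theorem, to a linear space of very degenerate polynomials.

In section~\ref{sec:height}, we deal with the Tate-Shafarevich group. Descent produces a fibre of Selmer corank one, whereas Heegner points require \emph{analytic} rank one. The two conditions agree if a certain $2$-adic height is non-zero. We force this by making the height non-integral, using a place with a very large component group.

In section~\ref{sec:pencils}, we carry out the descent for $N=1$, and in section~\ref{sec:higher}, we reduce the case $N\geq2$ to it.

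We now state the main results. For an irreducible binary form $f$, let $K_f$ be the field of definition of one of its roots in $\PP^1$. For $N=1$, we use the following conditions.
\begin{itemize}
\item[(H1)] The forms $b_1$, $b_2$ and $c$ are separable and irreducible over $\overline{\F}_q(t)$.
\item[(H2)] No quadratic extension of $K$ embeds into both $K_{b_1}$ and $K_{b_2}$, and none embeds into $K_c(\sqrt{b_1})$, where $b_1$ is evaluated at the root of $c$.
\item[(H3)] There are a place $w$ and a root $\theta\in\PP^1(K_w)$ of $b_2$ such that $a(\theta)$ is a non-zero square and $b_1(\theta)$ has odd valuation.
\end{itemize}
Condition (H2) plays the role of Condition~(D) in~\cite{CSS,CT01}. Under (H1) and (H3) the surface $X$ is smooth, and for $e=4$ it is a K3 surface.

\begin{maintheorem}[Theorem~\ref{thm:pencil}]
For every even $e\geq2$ there is a number $q_0(e)$ with the following property. Let $q\geq q_0(e)$ be odd, and let $a,b_1,b_2$ be binary forms of degree $e$ over $K=\F_q(t)$ satisfying \textup{(H1)--(H3)}. If the surface~\eqref{eq:X} has a point over every completion of $K$, then its $K$-rational points are Zariski dense.
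\end{maintheorem}

For $N\geq2$, only geometric hypotheses remain, and they hold for general forms. The case $e=2N+2$ gives Calabi-Yau varieties.

\begin{maintheorem}[Theorem~\ref{thm:higher}]
Let $N\geq2$, let $e\geq4$ be even and let $q\geq q_0(e)$ be odd. Assume that the hypersurfaces $b_1=0$, $b_2=0$ and $c=0$ in $\PP^N_K$ are geometrically normal, and that the first two meet transversally at some geometric point where $a\neq0$. If the variety~\eqref{eq:X} has a smooth point over every completion of $K$, then its $K$-rational points are Zariski dense.
\end{maintheorem}

The essential point is that $q_0(e)$ does not depend on the coefficients. Both theorems therefore apply, over one fixed global field, to varieties of unbounded height with any number of bad places. We do not prove the Hasse principle for arbitrary genus one fibrations, we say nothing about small or even $q$, and we obtain approximation only on the base of the fibration.

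\paragraph{Notation.}
Throughout, $k=\F_q$ has odd characteristic and $K=k(t)$. For a place $v$, we write $v(\cdot)$ for the normalised valuation, $\Ocal_v\subset K_v$ for the completed local ring and $|v|=q^{\deg v}$. The geometric Frobenius is $\Fr$. Cohomology is \'etale, and sheaves are constructible $\Q_2$-sheaves. For a sheaf $\Mcal$ on a smooth variety of dimension $D$, we put $\Mcal^*=\mathrm{R}\HHom(\Mcal,\Q_2)$. By duality, $\Mcal^*[D]$ lies in $\pD^{\geq0}$ for the perverse $t$-structure of~\cite{BBD}.

\section{Prime values of binary forms}\label{sec:primes}

The aim of this section is Theorem~\ref{thm:schinzel}.

\subsection{The divisor sheaves}

Let $\Wcal=\Ocal(c_1)\oplus\Ocal(c_2)$ on $\PP^1_k$. For $1\leq i\leq l$, let $f_i$ be a nowhere vanishing section of $\Sym^{d_i}(\Wcal^\vee)\otimes\Ocal(h_i)$ with $d_i\geq2$. We assume that, as binary forms over $\overline k(t)$, the $f_i$ are separable, irreducible and pairwise non-proportional. Put $f=\prod f_i$ and $d=\sum d_i$. We call $\tau\in\PP^1(\overline k)$ \emph{regular} if $f$ has $d$ distinct roots in the fibre over $\tau$. All but finitely many points are regular.

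The integer $n$ is always assumed to be large in terms of these data. Implied constants may depend on the data, but constants named $C$ depend \emph{only on $d$}. Let $V=\HH^0(\PP^1,\Wcal(n))$, and let $P$ be the projective space of lines in $V$, of dimension $D=2n+O(1)$. Since $f$ has no linear factor over $\overline k(t)$, the section $f_i(g)$ of $\Ocal(d_in+h_i)$ is non-zero for every non-zero $g\in V\otimes\overline k$. Hence
\[
  Z_i=\{(g,\tau)\in P\times\PP^1 : f_i(g)(\tau)=0\}
\]
is finite over $P$. Let $\Pcal_i$ be the direct image on $P$ of the constant sheaf on $Z_i$. For $\jj=(j_1,\dots,j_l)$, put $|\jj|=\sum j_i$ and
\[
  \Kcal_\jj=\bigotimes_{i=1}^l{\bigwedge}^{j_i}\Pcal_i .
\]
For $g\in P(k)$ one has
\begin{equation}\label{eq:det}
  \det(1-T\Fr\mid\Pcal_{i,g})=\prod_{v\mid f_i(g)}(1-T^{\deg v}).
\end{equation}

Until subsection~\ref{sub:conclusion} we work over $\overline k$. In local arguments we pull everything back along the smooth morphism $V\setminus\{0\}\to P$. On an \'etale neighbourhood of a point $g_0$, the scheme $\bigcup Z_i$ is a disjoint union of pieces indexed by the zeros $\tau$ of $f(g_0)$. Accordingly $\Pcal_i=\bigoplus_\tau\Pcal_{i,\tau}$, and $\Kcal_\jj$ is a direct sum of sheaves
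\begin{equation}\label{eq:summand}
  \bigotimes_\tau\Mcal_\tau,\qquad
  \Mcal_\tau=\bigotimes_i{\bigwedge}^{j_{i,\tau}}\Pcal_{i,\tau},\qquad \sum_\tau j_{i,\tau}=j_i .
\end{equation}
We put $j_\tau=\sum_ij_{i,\tau}$. If $\Mcal_\tau\neq0$, then $j_\tau$ is at most the multiplicity of $\tau$ as a zero of $f(g_0)$.

\subsection{Independence of the zeros}

Let $B\subset V\setminus\{0\}$ be the set of those $g$ for which the multiple zeros of $f(g)$ have total multiplicity at least $n/3$.

\begin{lemma}\label{lem:bad}
The set $B$ has codimension at least $n/(6d)$.
\end{lemma}
\begin{proof}
Fix $\tau$, a local parameter $t$ at $\tau$ and $m\geq2$. We first bound the codimension of the condition $f(g)\equiv0\bmod t^m$ on $g\bmod t^m$. In suitable coordinates $g=(y,z)$, the form $f$ is a unit times $\prod(y-\theta z)$, where $\theta$ runs through $d$ elements integral over $\overline k[[t]]$. One factor must have valuation at least $m/d$. So for given $z$ there are at most $d$ possibilities for $y\bmod t^{\lceil m/d\rceil}$, and the codimension is at least $m/d$. If $\tau$ is regular, it is also at least $2$: either $g(\tau)=0$, or $f$ is smooth at $g(\tau)$.

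For $g\in B$, the divisor of $f(g)$ contains a divisor $\Delta=\sum m_\tau\tau$ with all $m_\tau\geq2$ and $n/3\leq\deg\Delta\leq n/3+2$. The restriction map from $V$ to the sections over $\Delta$ is surjective. Each regular point of $\Delta$ depends on one parameter, and for the other points there are finitely many choices. Since $\max(2,m/d)-1\geq m/(2d)$, the codimension of $B$ is at least $(n/3)/(2d)$.
\end{proof}

\begin{lemma}\label{lem:determinacy}
Let $\tau$ be a zero of $f(g_0)$ of multiplicity $m$, and let $t$ be an affine coordinate vanishing at $\tau$. If $m=1$, the sheaves $\Pcal_{i,\tau}$ are constant near $g_0$. In general, they are \'etale locally pulled back along a morphism $\rho_\tau$ to $\A^{4m}$ whose differential at $g_0$ is reduction modulo $t^{2m}$, followed by an automorphism.
\end{lemma}
\begin{proof}
The first assertion is clear. Over the henselisation of $V$ at $g_0$, write $f_i(g)=W_iU_i$, where $W_i$ is monic and specialises to a power of $t$, and $U_i(0)$ is a unit. This factorisation is unique, and $\Pcal_{i,\tau}$ is the direct image of the constant sheaf on $W_i=0$. Let $W=\prod W_i$, of degree $m$. Define $\rho_\tau(g)=\rho$ by the division
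\[
  g=W^2Q+\rho,\qquad \deg\rho<2m .
\]
Then $f_i(\rho)\equiv W_iU_i\bmod W^2$, so $f_i(\rho)=W_iU_i'$ with $U_i'(0)$ a unit. By uniqueness, $W_i$ is the pull-back of the analogous factor on the space of pairs of polynomials of degree less than $2m$.

For a tangent vector $\dot g$ at $g_0$, one has $\dot\rho\equiv\dot g-2t^m\dot WQ\bmod t^{2m}$. Here $\dot W$ is determined by the variation of $f(g)$ modulo $t^m$, hence by $\dot g\bmod t^m$. So $\dot\rho$ is obtained from $\dot g\bmod t^{2m}$ by a unipotent automorphism.
\end{proof}

\begin{proposition}\label{prop:stalk}
Suppose that in~\eqref{eq:summand} there are $R'$ points $\tau$ with $\HHom(\Mcal_\tau,\Q_2)_{g_0}=0$. Then the stalk of $(\bigotimes_\tau\Mcal_\tau)^*$ at $g_0$ vanishes in degrees less than $\min(R',\,n/(6d)-1)$.
\end{proposition}
\begin{proof}
Consider the natural morphism
\[
  \varphi:\bigotimes_\tau\Mcal_\tau^*\longrightarrow\Big(\bigotimes_\tau\Mcal_\tau\Big)^*
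\]
on the \'etale neighbourhood $U$ of $g_0$. The stalk of its source at $g_0$ vanishes in degrees less than $R'$. It remains to bound the cone.

First, $\varphi$ is an isomorphism at every $g\in U$ outside $B$. Indeed, each zero $\tau'$ of $f(g)$ belongs to exactly one of the pieces indexed by $\tau$. Let $\sigma_\tau$ be the product of the morphisms $\rho_{\tau'}$ at $g$, taken over the multiple zeros in that piece. By Lemma~\ref{lem:determinacy}, we can write $\Mcal_\tau=\sigma_\tau^*\Ncal_\tau$ near $g$. The jets involved have total length less than $2n/3$, so $(\sigma_\tau)_\tau$ is smooth at $g$. Now use that $(-)^*$ commutes with external products and smooth pull-backs.

Second, source and target of $\varphi$ lie in $\pD^{\geq0}$ after a shift by $\dim U$. For the target this is clear. The source is the restriction of an external product to the diagonal of a power of $U$. External products are $t$-exact, and the diagonal is locally a complete intersection. If $\iota$ is the inclusion of the zero set of one function, then $\iota^*[-1]$ preserves $\pD^{\geq0}$ by~\cite[4.1.10]{BBD}. This gives the claim for the source.

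So the cone of $\varphi$, shifted by $\dim U$, lies in $\pD^{\geq-1}$. By Lemma~\ref{lem:bad}, its support has dimension at most $\dim U-n/(6d)$. Therefore the cone has no cohomology sheaves in degrees less than $n/(6d)-1$.
\end{proof}

\subsection{Vanishing of cohomology}

\begin{lemma}\label{lem:monodromy}
Let $\tau$ be regular, with local parameter $t$. Suppose that $g_0=t^mg'$ with $2\leq m\leq n/2$ and $f(g')(\tau)\neq0$. If $j_\tau>d$, then $\HHom(\Mcal_\tau,\Q_2)_{g_0}=0$.
\end{lemma}
\begin{proof}
Over the henselisation of $\PP^1$ at $\tau$, the form $f$ is a product of linear forms $L_1,\dots,L_d$, any two of which are a basis of $\Wcal^\vee$. Let $A$ be the henselian local ring of $V$ at $g_0$. The zeros of $L_\alpha(g)$ near $\tau$ are the roots of a monic polynomial $\omega_\alpha\in A[t]$ of degree $m$, whose differential at $g_0$ is $\dot g\mapsto L_\alpha(\dot g)/L_\alpha(g')\bmod t^m$. Hence, for $\alpha\neq\beta$, the morphism $(\omega_\alpha,\omega_\beta)$ to $\A^{2m}$ is smooth at $g_0$.

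Let $G\subset S_m^d$ be the Galois group of $\prod\omega_\alpha$ over the fraction field of $A$. The scheme of orderings of the roots of $\omega_\alpha$ is local and regular, hence integral. So $G$ surjects onto each factor $S_m$. At a generic point of the discriminant divisor of $\omega_\alpha$, exactly two of its roots coincide, and the other $\omega_\beta$ are separable. Inertia there gives a transposition in the factor $\alpha$ which is trivial in all other factors. Its conjugates generate that factor, so $G=S_m^d$.

The generic stalk of $\Mcal_\tau$ is a sum of representations $\bigotimes_\alpha\bigwedge^{u_\alpha}\Q_2^m$ with $\sum u_\alpha=j_\tau$. Some $u_\alpha$ is at least $2$, so there are no $G$-coinvariants. A morphism from $\Mcal_\tau$ to a constant sheaf is determined by its generic stalk, and the lemma follows.
\end{proof}

\begin{theorem}\label{thm:vanishing}
If $|\jj|\geq n/2$, then $\HH^{2D-\nu}(P_{\overline k},\Kcal_\jj)=0$ for all $\nu<n/(50d^3)$.
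\end{theorem}
\begin{proof}
By Poincar\'e duality, we must show that $\HH^\nu(P,\Kcal_\jj^*)=0$ in this range. Put $m=8d$. Let $R$ be maximal such that $n'=n-Rm\geq n/(80d^3)$, and let $h$ be a form on $\PP^1$ with $R$ distinct zeros, all regular and simple. The sections
\[
  g_0=h^mg',\qquad g'\in\HH^0(\PP^1,\Wcal(n')),
\]
form a linear subspace $P'\subset P$ of dimension $2n'+O(1)\geq n/(50d^3)$. Its complement is a union of $D-\dim P'$ affine open sets. By the affine Lefschetz theorem~\cite[4.1]{BBD}, the cohomology of $\Kcal_\jj$ on this complement vanishes in degrees at least $2D-\dim P'$. By duality, the restriction map
\[
  \HH^\nu(P,\Kcal_\jj^*)\longrightarrow\HH^\nu(P',\Kcal_\jj^*|_{P'})
\]
is injective for $\nu\leq\dim P'$. It thus suffices to prove that the stalks of $\Kcal_\jj^*$ along $P'$ vanish in degrees less than $n/(50d^3)$.

Fix $g_0=h^mg'$ and a non-zero summand~\eqref{eq:summand}. We have $f(g_0)=h^{dm}f(g')$. Call a zero of $h$ \emph{clean} if it is not a zero of $f(g')$. The remaining zeros of $f(g_0)$ have total multiplicity at most
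\[
  (dm+1)(dn'+O(1))\leq n/8 .
\]
Let $R'$ be the number of clean zeros with $j_\tau>d$. Since $dR\leq n/8$, we get
\[
  n/2\leq|\jj|\leq n/8+dR+dmR'\leq n/4+8d^2R' .
\]
Thus $R'\geq n/(32d^2)$. Now apply Lemma~\ref{lem:monodromy} and Proposition~\ref{prop:stalk}.
\end{proof}

\subsection{Betti numbers}

Write $\beta(Y,\Lcal)$ for the total dimension of $\HH^*_c(Y,\Lcal)$. We use Katz's bound~\cite[Theorem~12]{Ka01}: if $Y\subset\A^M$ is defined by $M'$ equations of degree at most $d'$, then
\begin{equation}\label{eq:katz}
  \beta(Y,\Q_2)\leq3(d'+2)^{M+M'} .
\end{equation}

\begin{proposition}\label{prop:betti}
One has $\beta(P,\Kcal_\jj)\leq C^n$ for all $\jj$.
\end{proposition}
\begin{proof}
We may assume that $j_i\leq d_in+h_i$. Let $Y$ parametrise a point $g\in P$ together with reduced divisors $\Delta_i$ of degree $j_i$ contained in the divisor of $f_i(g)$. Let $\Lcal$ be the product of the sign local systems of the $\Delta_i$. An exterior power of $\Pcal_i$ is the sign-isotypic part of the direct image from a fibre power of $Z_i$, and the diagonals do not contribute to it. Hence $\HH^*(P,\Kcal_\jj)=\HH^*_c(Y,\Lcal)$.

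Stratify $P$ by affine spaces, and stratify $Y$ further by the set of $i$ with $\infty\in\Delta_i$. On a stratum, represent the finite part of $\Delta_i$ by a monic polynomial $H_i$. If $\deg H_i>0$, reducedness is expressed by $u_iH_i+v_iH_i'=1$, where $H_i'$ is the derivative and $u_i,v_i$ are uniquely determined polynomials of degree less than $\deg H_i$. Divisibility is expressed by $f_i(g)=H_iQ_i$ and, if $\infty\in\Delta_i$, by the vanishing of one coefficient. So each stratum is cut out by at most $Cn$ equations in a smooth affine variety, itself defined by at most $Cn$ equations in at most $Cn$ variables. All equations have degree at most $d$.

Cover the complement of the stratum in this smooth variety by the open sets on which one of the equations is invertible. By the Mayer-Vietoris spectral sequence, which costs a factor $2^{Cn}$, it suffices to bound $\beta(U,\Lcal)$ for a smooth equidimensional $U$ defined by at most $Cn$ equations of degree at most $d+1$ in at most $Cn$ variables. Here $\Lcal$ is lisse of rank one and of order at most $2$.

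Let $U'$ be a general hyperplane section of $U$. The group $\HH^\nu(U,\Lcal)$ vanishes for $\nu>\dim U$, and it injects into $\HH^\nu(U',\Lcal)$ for $\nu<\dim U$ by~\cite[Corollary~3.4.1]{Ka93}. With Poincar\'e duality, this gives
\[
  \beta(U,\Lcal)\leq|\chi(U,\Lcal)|+2\beta(U',\Lcal).
\]
As the order of $\Lcal$ is prime to the characteristic, $\chi(U,\Lcal)=\chi(U,\Q_2)$ by~\cite{Il}. This is bounded by~\eqref{eq:katz}, and we conclude by induction on the dimension.
\end{proof}

\subsection{Conclusion}\label{sub:conclusion}

\begin{proposition}\label{prop:primes}
Let $q$ be odd and sufficiently large in terms of $d$. For all large $n$, there is a $g\in V$ such that the divisor of each $f_i(g)$ is a single place with multiplicity one.
\end{proposition}
\begin{proof}
Let $\Lambda(f_i(g))$ be $\deg v$ if $v$ is the only place dividing $f_i(g)$, and $0$ otherwise. This is minus the derivative of~\eqref{eq:det} at $T=1$. Hence
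\begin{equation}\label{eq:sum}
  \sum_{g\in P(k)}\prod_i\Lambda(f_i(g))=(-1)^l\sum_\jj j_1\cdots j_l\,S_\jj,
  \qquad S_\jj=(-1)^{|\jj|}\sum_{g\in P(k)}\operatorname{Tr}(\Fr\mid\Kcal_{\jj,g}).
\end{equation}
The sheaf $\Kcal_\jj$ is pointwise pure of weight $0$. By the trace formula, Deligne's bound~\cite[3.3.1]{De}, Theorem~\ref{thm:vanishing} and Proposition~\ref{prop:betti},
\[
  |S_\jj|\leq C^nq^{D-n/(100d^3)}\qquad\text{for }|\jj|\geq n/2 .
\]
For $q$ large in terms of $d$, these terms contribute $o(q^D)$ to~\eqref{eq:sum}.

The space $V$ surjects onto the sections over any divisor of degree less than $n/2$. So for $|\jj|<n/2$ we have $S_\jj=a_\jj|V|/(q-1)+O(1)$, where $a_\jj$ is the coefficient of $T_1^{j_1}\cdots T_l^{j_l}$ in
\[
  A(T_1,\dots,T_l)=\prod_vA_v,\qquad
  A_v=\frac1{|v|^2}\sum_{g\in\Wcal\otimes k(v)}\ \prod_{i:\,f_i(g)=0}(1-T_i^{\deg v}).
\]
The error $O(1)$ comes from $g=0$. Fix $\varrho>1$ with $\varrho^{2l}<q$, and let $r_i(v)$ be the number of roots of $f_i$ over $k(v)$. On the polydisc $|T_i|\leq\varrho$ and for almost all $v$,
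\[
  A_v=1-\sum_ir_i(v)\frac{T_i^{\deg v}}{|v|}+O\big(\varrho^{l\deg v}|v|^{-2}\big).
\]
Let $\zeta_i(T)$ be the zeta function of the field $K_{f_i}$, whose constant field is $k$. It follows that $A=G\prod_i\zeta_i(T_i/q)^{-1}$, where the Euler product $G$ converges absolutely on the polydisc. If $q\geq d$, then $f$ takes a non-zero value on every $\Wcal\otimes k(v)$, so $G(1,\dots,1)>0$. By Weil's theorem, $\zeta_i(T/q)^{-1}$ is holomorphic for $|T|<\sqrt q$, and it has a simple zero at $T=1$ with negative derivative. Therefore $(-1)^l\sum j_1\cdots j_l\,a_\jj$ converges absolutely to a positive number, and~\eqref{eq:sum} is asymptotic to a positive multiple of $q^D$.

It remains to discard proper prime powers. For these, $f_i(g)=HH_1^2$ with forms $H,H_1$ on $\PP^1$ and $\deg H_1\geq(d_in+h_i)/3$. For $g\neq0$, such an equation forces $g\in B$. So for fixed $\deg H_1$, the variety of triples $(g,H,H_1)$ with $g\neq0$ has dimension at most $D+2-n/(6d)$ by Lemma~\ref{lem:bad}. Its degree is at most $C^n$ by B\'ezout's theorem. Hence it has at most $C^nq^{D+2-n/(6d)}$ rational points, and these contribute $o(q^D)$ to~\eqref{eq:sum}.
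\end{proof}

For a binary form $f$ over $K$ and $\lambda\in\PP^1(K_v)$, we compute $v(f(\lambda))$ using coordinates of $\lambda$ which generate the unit ideal of $\Ocal_v$.

\begin{theorem}[Schinzel's hypothesis for binary forms]\label{thm:schinzel}
Let $q$ be odd and sufficiently large in terms of $d$. Let $f_1,\dots,f_l$ be pairwise non-proportional separable binary forms over $K$ of total degree $d$, each of degree at least $2$ and irreducible over $\overline k(t)$. Let $S$ be a finite set of places outside which the $f_i$ are integral with non-zero reduction, and let $\Omega_v\subset\PP^1(K_v)$ be non-empty and open for $v\in S$. Then there are a point $\lambda\in\PP^1(K)$ lying in every $\Omega_v$ and places $\pi_1,\dots,\pi_l\notin S$ such that
\[
  \pi_i(f_i(\lambda))=1,\qquad v(f_i(\lambda))=0\quad\text{for }v\notin S\cup\{\pi_i\}.
\]
\end{theorem}
\begin{proof}
For $v\in S$, choose a uniformiser $\varpi$ and a basis $\epsilon_1,\epsilon_2$ of $K_v^2$ such that $[\epsilon_1]\in\Omega_v$ is not a root of any $f_i$. Put $\Wcal_v=\Ocal_v\epsilon_1+\Ocal_v\varpi^M\epsilon_2$. For large $M$,
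\[
  f_i(y\epsilon_1+z\varpi^M\epsilon_2)/f_i(\epsilon_1)\equiv y^{d_i}\bmod\varpi ,
\]
and each element of $\Wcal_v$ for which $y$ is a unit defines a point of $\Omega_v$. For $v\notin S$, put $\Wcal_v=\Ocal_v^2$. These lattices define a vector bundle $\Wcal$ on $\PP^1$, which is a sum of two line bundles. The coefficients of $f_i$ in local bases of $\Wcal$ generate a fractional ideal, isomorphic to some $\Ocal(h_i)$.

Let $\lambda$ be the point defined by a section $g$ from Proposition~\ref{prop:primes}, and let $\pi_i$ be the divisor of $f_i(g)$. For large $n$, these places lie outside $S$, so $\lambda\in\Omega_v$ for $v\in S$. The section $g$ vanishes nowhere, since $f_1(g)$ has no multiple zero. This gives the assertion on valuations.
\end{proof}

\section{The height pairing in Selmer corank one}\label{sec:height}

Let $E/K$ be a non-isotrivial elliptic curve with minimal regular model $\Ecal\to\PP^1$ and zero section $O$. Let $\Phi_v$ be the geometric component group of the N\'eron model at $v$. The compact Selmer group $S_2(E)=\varprojlim_n\Sel_{2^n}(E)$ fits into an exact sequence
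\begin{equation}\label{eq:selmer}
  0\to E(K)\otimes\Z_2\to S_2(E)\to T_2\Sha(E)\to0 .
\end{equation}
An element $\xi\in S_2(E)$ has a localisation $\xi_v\in E(K_v)/2$ at each place.

We use the following consequence of the Gross-Zagier formula over function fields. In this generality it is due to Qiu~\cite{Qi}, after work of Ulmer~\cite{Ul} and of Yun and Zhang~\cite{YZ}.

\begin{theorem}\label{thm:GZ}
If $L(E,s)$ has a simple zero at $s=1$, then $E(K)$ has rank one and $\Sha(E)$ is finite.
\end{theorem}

Let $M$ be the orthogonal complement in $\HH^2(\Ecal_{\overline k},\Q_2(1))$ of the zero section and the fibre components. By~\cite{Ta} and~\cite[\S\S\,3--4]{Gr}, one has $\Br(\Ecal)=\Sha(E)$ and $\Br(\Ecal_{\Ocal_v})[2^\infty]=0$, as well as
\begin{equation}\label{eq:L}
  L(E,s)=\det(1-q^{1-s}\Fr\mid M),\qquad \dim M^{\Fr}=\rk_{\Z_2}S_2(E).
\end{equation}
The analytic rank equals $\dim M^{\Fr}$ exactly when the cup product on $M^{\Fr}$ is non-degenerate; see Tate~\cite{Ta}, Schneider~\cite{Sc} and, over bases of any dimension, Keller~\cite[section~2]{Ke}. We verify this by means of the local terms in Shioda's height formula~\cite{Sh}.

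\begin{lemma}\label{lem:lift}
Let $\xi\in S_2(E)$, let $w$ be a place, and let $Q\in E(K_w)$ represent $\xi_w$. There is a class $\eta\in\HH^2(\Ecal,\Z_2(1))$ whose image in $\HH^2(\Ecal_{\Ocal_w},\mu_2)$ is the class of $Q-O$ plus a vertical divisor.
\end{lemma}
\begin{proof}
On the classes in $\HH^2(\Ecal,\mu_{2^n})$ of degree zero on the generic fibre, the Hochschild-Serre spectral sequence defines a map to $\HH^1(K,E[2^n])$. With a suitable sign, it sends the class of $Q'-O$ to the Kummer class of $Q'$, for $Q'\in E(K)$. It is compatible with the isomorphism $\Br(\Ecal)=\Sha(E)$, which comes from the same spectral sequence for $\mathbf G_m$. By the Kummer sequences for $\mathbf G_m$ and for $E$, its image is $\Sel_{2^n}(E)$. The source is finite, so we can lift $\xi$ to a class $\eta$ in the limit.

Since $\Br(\Ecal_{\Ocal_w})[2]=0$, the image of $\eta$ in $\HH^2(\Ecal_{\Ocal_w},\mu_2)$ is the class of a divisor of even degree on the generic fibre. Subtracting an even multiple of $O$, we can take it to be $Q'-O$ plus a vertical divisor, with $Q'\in E(K_w)$. By functoriality, $Q'\equiv Q\bmod2E(K_w)$, so we may replace $Q'$ by $Q$.
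\end{proof}

\begin{theorem}\label{thm:height}
Assume that $S_2(E)$ has rank one and that $E$ has split multiplicative reduction of type $\mathrm I_m$ at a place $w$, where
\begin{equation}\label{eq:large}
  \ord_2m>\ord_2(\deg w)+\ord_2|\Phi_v|\qquad\text{for all }v\neq w .
\end{equation}
If some $\xi\in S_2(E)$ has non-zero image in $\Phi_w/2$, then $\Sha(E)$ is finite.
\end{theorem}
\begin{proof}
Take $\eta$ from Lemma~\ref{lem:lift}, and regard it as a $\Fr$-invariant class on $\Ecal_{\overline k}$. The lattice spanned by the zero section and the fibre components is the orthogonal sum of a unimodular lattice of rank two and root lattices $R_\tau$, for $\tau\in\PP^1(\overline k)$. If $\tau$ lies over $v$, then $R_\tau^\vee/R_\tau=\Phi_v$. Decompose orthogonally
\[
  \eta=\eta_M+\eta_0+\sum_\tau\eta_\tau ,
\]
with $\eta_M\in M^{\Fr}$, with $\eta_0$ in the unimodular part, and with $\eta_\tau\in R_\tau^\vee\otimes\Z_2$. Then $\eta^2$ and $\eta_0^2$ lie in $\Z_2$, and $\eta_\tau^2\in|\Phi_v|^{-1}\Z_2$.

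Let $\tau$ lie over $w$. By Lemma~\ref{lem:lift}, the class $\eta_\tau$ is non-zero in $\Phi_w/2$, so it generates the cyclic group $\Phi_w\otimes\Z_2$. The discriminant form is non-degenerate, whence $\ord_2(\eta_\tau^2)=-\ord_2m$. By Frobenius invariance, the $\deg w$ points over $w$ give the same value. Their total contribution has valuation $\ord_2(\deg w)-\ord_2m$. By~\eqref{eq:large}, this is smaller than the valuation of each other term on the right of
\[
  \eta_M^2=\eta^2-\eta_0^2-\sum_\tau\eta_\tau^2 .
\]
Therefore $\eta_M^2\neq0$.

By~\eqref{eq:L}, the class $\eta_M$ spans $M^{\Fr}$. Its orthogonal complement in $M$ is thus a $\Fr$-stable complement without non-zero fixed vectors. So $L(E,s)$ has a simple zero at $s=1$, and Theorem~\ref{thm:GZ} applies.
\end{proof}

\section{Proof of the Hasse principle for pencils}\label{sec:pencils}

In this section $N=1$. For $\lambda\in\PP^1$ with $bc(\lambda)\neq0$, let $X_\lambda$ be the fibre of $X$. When $\lambda$ is fixed, we write $a,b_i,b,c$ for the values of the forms. As $e$ is even, a change of the coordinates of $\lambda$ multiplies $a,b_1,b_2$ by a common square, and this does not affect the curves and square classes below.

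\subsection{Descent by a $2$-isogeny}

Consider the curves
\[
  E:\ y^2=x^3+ax^2+bx,\qquad E':\ y^2=x^3-2ax^2+cx
\]
and the dual $2$-isogenies $\phi:E\to E'$ and $\psi:E'\to E$. We recall some standard facts; see~\cite[X.4]{Si} and~\cite[I.3, I.6]{Mi}. Over a field $L$, the $x$-coordinate defines injections
\[
  \delta:E(L)/\psi E'(L)\to L^\times/L^{\times2},\qquad
  \delta':E'(L)/\phi E(L)\to L^\times/L^{\times2},
\]
with $\delta(0,0)=b$ and $\delta'(0,0)=c$. The curve $X_\lambda$ is the $\psi$-covering with class $b_1$. So it has an $L$-point if and only if $b_1\in\delta(E(L))$.

Let $W_v=W_v(\lambda)$ and $W_v'=W_v'(\lambda)$ be the images of $\delta$ and $\delta'$ over $K_v$. By local duality, they are exact annihilators of each other under the Hilbert symbol. They are locally constant in $\lambda\in\PP^1(K_v)$, because solubility is locally constant in a smooth proper family. Over $K$, they define Selmer groups $\Sel,\Sel'\subset K^\times/K^{\times2}$, and
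\begin{equation}\label{eq:descent}
\begin{gathered}
  \Sel/\delta(E(K))=\Sha(E')[\psi],\qquad \Sel'/\delta'(E'(K))=\Sha(E)[\phi],\\
  |\delta(E(K))|\cdot|\delta'(E'(K))|=2^{2+\rk E(K)} .
\end{gathered}
\end{equation}

\begin{lemma}\label{lem:local}
Suppose that $a,b\in\Ocal_v$.

\textup{(a)} If $v(b)=v(c)=0$, then $W_v=W_v'$ consists of the classes of even valuation.

\textup{(b)} If $v(b)=0$ and $v(c)=1$, then $W_v$ is trivial and $W_v'=K_v^\times/K_v^{\times2}$.

\textup{(c)} If $v(b)=1$ and $v(c)=0$, then $W_v=K_v^\times/K_v^{\times2}$ and $W_v'$ is trivial.

\textup{(d)} If $a\in\Ocal_v^{\times2}$ and $v(b)\geq2$, then $E$ has split multiplicative reduction of type $\mathrm I_{2v(b)}$, and $W_v$ contains all classes of odd valuation. If $\delta(Q)$ has odd valuation, then $Q$ has non-zero image in $\Phi_v/2$.
\end{lemma}
\begin{proof}
Part (a) is the case of good reduction. For (b), write $y^2=x((x+a/2)^2-c/4)$. Since $a$ is a unit, parity of valuations excludes $v(x+a/2)>0$. So the second factor is a non-zero square, and $x$ is a square. Also $b\equiv a^2/4$ is a square. Hence $W_v$ is trivial, and duality gives $W_v'$. Part (c) is (b) for $E'$.

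In (d), the reduction type can be read off from the equation and its discriminant $16b^2c$. If $v(x)=1$, then $x^2(a+x+b/x)$ is a square, which gives the assertion on $W_v$. A point with non-singular reduction has an $x$-coordinate of even valuation. So $v\circ\delta\bmod2$ factors through $\Phi_v/2$.
\end{proof}

\subsection{Choice of the local conditions}

An \emph{admissible datum} consists of a finite set of places $S$ and points $\lambda_v\in\PP^1(K_v)$, for $v\in S$, with the following two properties. Outside $S$, the forms $a,b_1,b_2$ are integral and the reduction of $b_1b_2c$ has $4e$ distinct roots. For $v\in S$, the fibre $X_{\lambda_v}$ is smooth and has a $K_v$-point. To such a datum we attach the finite group
\[
  \mathcal A=\{\alpha\in K^\times/K^{\times2} : \alpha\in W_v(\lambda_v)\text{ for }v\in S,\ v(\alpha)\text{ even for }v\notin S\},
\]
and the group $\mathcal A'$ defined in the same way using $W_v'$. Poitou-Tate duality~\cite[8.7.9]{NSW} gives
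\begin{equation}\label{eq:PT}
  \dim\mathcal A-\dim\mathcal A'=\sum_{v\in S}(\dim W_v(\lambda_v)-1).
\end{equation}
The next lemma is a form of Swinnerton-Dyer's procedure for shrinking Selmer groups.

\begin{lemma}\label{lem:kill}
Assume \textup{(H1)} and \textup{(H2)}. Every admissible datum can be extended to one for which $\mathcal A$ and $\mathcal A'$ are trivial.
\end{lemma}
\begin{proof}
Let $\alpha\in\mathcal A$ be non-trivial. By (H2), it is not a square in $K_c(\sqrt{b_1})$. By Chebotarev's theorem, there is a place $v\notin S$ such that this field embeds into $K_v$ and $\alpha$ is not a square in $K_v$. Near the corresponding root of $c$, choose $\lambda_v$ such that $v(c(\lambda_v))=1$ and $b_1(\lambda_v)$ is a square. The enlarged datum is admissible. By Lemma~\ref{lem:local}(b), the dimension of $\mathcal A$ drops by one. By~\eqref{eq:PT}, that of $\mathcal A'$ does not change.

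Now let $\alpha\in\mathcal A'$ be non-trivial. By (H2), it is not a square in $K_{b_i}$ for some $i$. In the same way we find $v\notin S$ at which $\alpha$ is not a square, and $\lambda_v$ with $v(b_i(\lambda_v))=1$. By Lemma~\ref{lem:local}(c), the enlarged datum is admissible and the dimension of $\mathcal A'$ drops by one. By~\eqref{eq:PT}, that of $\mathcal A$ does not change. Finitely many such steps suffice.
\end{proof}

\subsection{Conclusion}

Let $q_0(e)$ be a bound for which Theorem~\ref{thm:schinzel} holds with $d=4e$.

\begin{theorem}\label{thm:pencil}
Let $q\geq q_0(e)$ be odd. Assume \textup{(H1)--(H3)}, and assume that $X(K_v)\neq\emptyset$ for all $v$. Let $S_0$ be a finite set of places not containing $w$. For $v\in S_0$, let $\lambda_v\in\PP^1(K_v)$ be such that $X_{\lambda_v}$ is smooth and has a $K_v$-point. Then there is a $\lambda\in\PP^1(K)$, arbitrarily close to these $\lambda_v$, such that $X_\lambda(K)$ is infinite. In particular, $X(K)$ is Zariski dense.
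\end{theorem}
\begin{proof}
\emph{Choice of the fibre.} Take $S\supset S_0\cup\{w\}$ large enough for the first property of an admissible datum. Since $X$ is smooth, $X(K_v)$ is Zariski dense, and we can choose suitable $\lambda_v$ for all $v\in S\setminus\{w\}$. One always has $|\Phi_v|\leq\max(4,-v(j(E)))$. So there is a number $\kappa\geq4$ which bounds $|\Phi_v|$ in neighbourhoods of these $\lambda_v$.

The root $\theta$ in (H3) is simple. As $\lambda_w$ approaches $\theta$, the valuation of $b_2(\lambda_w)$ takes all sufficiently large values, while the valuations and square classes of $a(\lambda_w)$ and $b_1(\lambda_w)$ stay fixed. Choose $\lambda_w$ such that $w(b/a^2)=2^\nu>\kappa\deg w$. After dividing $a,b_1,b_2$ by the square $a$, we are in the situation of Lemma~\ref{lem:local}(d). Since $w(b_1)$ is odd, the fibre has a $K_w$-point.

We now have an admissible datum. Extend it as in Lemma~\ref{lem:kill}, and apply Theorem~\ref{thm:schinzel} to $b_1,b_2,c$ and small neighbourhoods of the $\lambda_v$. We obtain $\lambda\in\PP^1(K)$ and places $\pi_1,\pi_2,\pi_3\notin S$. They are distinct, because the three forms have no common roots modulo places outside $S$. At these places and at those added in Lemma~\ref{lem:kill}, the curve $E$ has type $\mathrm I_1$ or $\mathrm I_2$. At $w$ it has split type $\mathrm I_m$ with $m=2^{\nu+1}$. Hence $E$ is non-isotrivial and~\eqref{eq:large} holds.

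\emph{The Selmer groups.} We have $b\in\Sel$ and $c\in\Sel'$. By construction and Lemma~\ref{lem:local}, $b_1\in W_v$ for every $v\neq\pi_3$. So the Hilbert symbol $(b_1,c)_v$ is trivial for these $v$, and by reciprocity it is trivial at $\pi_3$ too. There $b_1$ is a unit and $c$ is a uniformiser, so $b_1$ is a square. Thus $b_1,b_2\in\Sel$.

Any element of $\Sel$ can be multiplied by powers of $b_1$ and $b_2$ so as to have even valuation at $\pi_1$ and $\pi_2$. By Lemma~\ref{lem:local} it then lies in $\mathcal A$, which is trivial. The same argument applies to $\Sel'$, with $c$ and $\pi_3$. Therefore
\[
  \Sel=\langle b_1,b_2\rangle\cong(\Z/2)^2,\qquad \Sel'=\langle c\rangle\cong\Z/2 .
\]
If $X_\lambda(K)\neq\emptyset$, then~\eqref{eq:descent} shows that $E$ has rank one, and so $X_\lambda(K)$ is infinite.

\emph{Existence of a point.} Suppose that $X_\lambda(K)=\emptyset$. By~\eqref{eq:descent}, $E$ has rank zero, $\Sha(E)[\phi]=0$, and $\Sha(E')[\psi]$ has order two and is generated by $[X_\lambda]$. Since $\phi\psi=2$, we get $\Sha(E')[2]=\Sha(E')[\psi]$. So $\Sha(E')[2^\infty]$ is a non-trivial cyclic group or $\Q_2/\Z_2$. The Cassels-Tate pairing is alternating, and it is non-degenerate modulo the divisible subgroup. This excludes the first possibility. Hence $\Sha(E)[2^\infty]$ also has corank one, and $S_2(E)$ has rank one by~\eqref{eq:selmer}.

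Choose $\gamma_n\in\Sha(E')$ with $\gamma_0=[X_\lambda]$ and $2\gamma_{n+1}=\gamma_n$. As $\psi\gamma_0=0$, the sequence $(\psi\gamma_n)$ is an element of $T_2\Sha(E)$. Lift it to $\xi\in S_2(E)$. The map $\phi:E[2]\to E'[\psi]=\mu_2$ sends $\xi\bmod2$ to a class $\alpha\in\Sel$, and locally $\alpha=\delta(\xi_v)$. The image of $\alpha$ in $\Sha(E')$ is $\phi\psi\gamma_1=[X_\lambda]$, so $\alpha$ is $b_1$ or $b_1b$. Since $w(b_1)$ is odd and $w(b)$ is even, $w(\alpha)$ is odd. By Lemma~\ref{lem:local}(d), $\xi$ has non-zero image in $\Phi_w/2$. Theorem~\ref{thm:height} now shows that $\Sha(E)$ is finite, which is a contradiction.

Varying the approximation conditions, we get infinitely many fibres with infinitely many rational points. This proves the last assertion.
\end{proof}

\begin{remark}
Apart from ensuring that $b_1$ and $b_2$ are not proportional, (H3) is used only to exclude a divisible Tate-Shafarevich group. If one assumes that these groups are finite, it can be replaced by that non-proportionality.
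\end{remark}

\section{Reduction to the case of a line as a base}\label{sec:higher}

Let $N\geq2$ and $e\geq4$. Denote the hypersurfaces $b_1=0$, $b_2=0$ and $c=0$ by $Y_1$, $Y_2$ and $Y_3$. We assume that they are geometrically normal, hence geometrically integral, and that $Y_1$ and $Y_2$ meet transversally at some geometric point where $a\neq0$.

These assumptions hold for general forms. Indeed, the hypersurfaces $a=0$, $Y_1$ and $Y_2$ are then smooth and transversal. By the usual count of conditions on $1$-jets, $Y_3$ is singular only along $a=b_1=b_2=0$, which has codimension two in $Y_3$.

Let $P_0,P_1$ be vectors of $N+1$ indeterminates, spanning the generic line over $K(P_0,P_1)$. By Bertini's theorem, this line meets the $Y_i$ transversally, in disjoint sets $\Sigma_i$. Let $\widetilde Y_3\to Y_3$ be the double cover defined by $\sqrt{b_1}$, and let $\widetilde\Sigma_3$ be the preimage of $\Sigma_3$. Let $\Gamma$ be the Galois group over $K(P_0,P_1)$ of the field of definition of all these points.

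\begin{lemma}\label{lem:galois}
The group $\Gamma$ is doubly transitive on each $\Sigma_i$. It is transitive on $\widetilde\Sigma_3$, and this $\Gamma$-set has no quotient with two elements.
\end{lemma}
\begin{proof}
Two distinct points determine a line. So the pairs of distinct points of $\Sigma_i$, together with the vectors $P_0,P_1$, are parametrised by an irreducible variety fibred over an open part of $Y_i\times Y_i$. This proves the first assertion.

Suppose that $b_1$ has a square root on $Y_3$ over $\overline K$. By normality, it is a regular section of $\Ocal(e/2)$, so it is the restriction of a form $h$. Then $c$ divides $b_1-h^2$. Since $c$ has degree $2e$, this gives $b_1=h^2$, which is false. Hence $\widetilde Y_3$ is geometrically integral. As before, $\Gamma$ is transitive on the pairs in $\widetilde\Sigma_3$ with distinct images in $\Sigma_3$. A partition of $\widetilde\Sigma_3$ into two blocks of size $2e$ has such a pair inside a block and another one meeting both blocks. So it is not preserved by $\Gamma$.
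\end{proof}

\begin{theorem}\label{thm:higher}
Under the assumptions of this section, let $q\geq q_0(e)$ be odd. If $X$ has a smooth point over every $K_v$, then $X(K)$ is Zariski dense.
\end{theorem}
\begin{proof}
By Hilbert's irreducibility theorem, we can specialise $P_0$ to a vector over $K$ with $bc(P_0)\neq0$, in such a way that the intersection points stay distinct and the Galois group over $K(P_1)$ is still $\Gamma$. The smooth genus one curve $X_{P_0}$ has a $K_v$-point for all $v$ outside a finite set $S$. For $v\in S$, there is a non-empty open set $\Omega_v\subset K_v^{N+1}$ of vectors over which the fibre is smooth and has a $K_v$-point.

Choose a transversal point $Q$ of $Y_1\cap Y_2$ with $a(Q)\neq0$ which is defined over a separable extension of $K$. Choose $w\notin S$ completely split in $K(Q,\sqrt{a(Q)})$. In an affine chart, $b_1$ is a submersion on $Y_2(K_w)$ near $Q$. So there is a non-empty open set of smooth points $\theta\in Y_2(K_w)$ at which $a$ is a non-zero square and $b_1$ has odd valuation. This set is Zariski dense in $Y_2$, and the projection of $Y_2$ from $P_0$ is generically \'etale. By the inverse function theorem, there is a non-empty open set $\Omega_w\subset K_w^{N+1}$ of vectors $P_1$ such that the line through $P_0$ and $P_1$ contains such a point $\theta$.

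Hilbert's irreducibility theorem is compatible with weak approximation~\cite[Lemma~3.4]{Ge}. So there is a Zariski dense set of $P_1\in K^{N+1}$ which lie in $\Omega_v$ for all $v\in S\cup\{w\}$ and for which the intersection points are distinct, with Galois group $\Gamma$ over $K$. Restrict $a,b_1,b_2$ to the line through $P_0$ and such a $P_1$. The resulting surface is everywhere locally soluble and satisfies (H3).

By Lemma~\ref{lem:galois}, it satisfies (H2). Moreover, the separable extensions $K_{b_1}$, $K_{b_2}$ and $K_c$ of $K$ have no proper intermediate fields and are not Galois. So they are linearly disjoint from $\overline k(t)$, which is (H1). Theorem~\ref{thm:pencil} shows that the rational points of the surface are Zariski dense. These surfaces have Zariski dense union in $X$.
\end{proof}

\end{document}
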